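\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title[The boundary of a fibered cone and asymmetry of stretch factors]{The boundary of a fibered cone and the asymmetry of stretch factors of free group automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C_N$ be the supremum of $\log\lambda(\phi^{-1})/\log\lambda(\phi)$ over the fully irreducible outer automorphisms $\phi$ of the free group of rank $N$, where $\lambda$ denotes the stretch factor. Handel and Mosher proved that $C_N$ is finite, and Dowdall, Kapovich and Leininger proved that it is unbounded in $N$. We show that the growth is linear:
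$$2N-2\le C_N\le 3N-4\qquad (N\ge 3).$$
For $N\ge4$, the examples behind the lower bound can also be obtained from fibered classes which run to the boundary of a fibered cone, by Dehn filling along the boundary slope of the fiber. The upper bound holds for all outer automorphisms, and is proved by counting trace functions.
\end{abstract}
\maketitle

\section{Introduction}
\label{section_intro}

Let $F_N$ be the free group of rank $N\ge2$ with a fixed basis. For $w\in F_N$ we write $|w|$ for its word length and $\|w\|$ for its cyclically reduced length. For $\Phi\in\Aut(F_N)$, let $|\Phi|$ be the largest length of the image of a basis element. For $\phi\in\Out(F_N)$, let $\|\phi\|$ be the least value of $|\Phi|$ over the representatives $\Phi$ of $\phi$. The {\it stretch factor} of $\phi$ is
$$\lambda(\phi)=\lim_{k\to\infty}\|\phi^k\|^{1/k}.$$
It does not depend on the basis. We call $\log\lambda(\phi)$ the {\it entropy} and $(N-1)\log\lambda(\phi)$ the {\it normalized entropy} of $\phi$.

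An element $\phi$ is {\it fully irreducible} if no positive power of $\phi$ preserves the conjugacy class of a proper nontrivial free factor. Such elements play the role of pseudo-Anosov mapping classes. For them $\lambda(\phi)>1$ is the Perron--Frobenius eigenvalue of a train track representative, see \cite{BH}. A pseudo-Anosov and its inverse have the same dilatation, but $\lambda(\phi)$ and $\lambda(\phi^{-1})$ may differ. The extent of this asymmetry is measured by
$$C_N=\sup\Bigl\{\frac{\log\lambda(\phi^{-1})}{\log\lambda(\phi)}\ \Big|\ \phi\in\Out(F_N)\text{ is fully irreducible}\Bigr\}.$$
We have $C_2=1$, since every element of $\Out(F_2)$ comes from the once-punctured torus.

\begin{thm}[\cite{HM}]
\label{thm_HM}
For every $N\ge 2$, the constant $C_N$ is finite.
\end{thm}

Algom-Kfir and Bestvina \cite{AB} found a second proof of Theorem~\ref{thm_HM}. It uses a sum over the mod $2$ homology classes of all double covers of a graph, and the resulting bound on $C_N$ is exponential in $N$. Dowdall, Kapovich and Leininger \cite{DKL1} proved that $C_N$ is unbounded. Ladra, Silva and Ventura \cite{LSV} studied the corresponding problem for norms. They deduced from \cite{AB} that $\|\phi^{-1}\|$ is bounded by a polynomial in $\|\phi\|$, and showed that its degree must be at least $N-1$. The exponent $N-1$ is the one which occurs for integer matrices. As far as we know, the following question has remained open, with a gap between linear and exponential growth.

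\begin{ques}
\label{ques_growth}
How fast does $C_N$ grow with $N$?
\end{ques}

\begin{thm}
\label{thm_main}
For every $N\ge3$ we have
$$2N-2\le C_N\le 3N-4.$$
\end{thm}

\noindent
Thus the growth is linear, and free group automorphisms can be twice as asymmetric as integer matrices. The upper bound is a consequence of an inequality which needs no irreducibility.

\begin{thm}
\label{thm_UpperBound}
For each $N\ge2$ there is a constant $K_N$ with the following properties.
\begin{enumerate}
\item[(1)] $\|\phi^{-1}\|\le K_N\|\phi\|^{3N-4}$ and $\lambda(\phi^{-1})\le\lambda(\phi)^{3N-4}$ for all $\phi\in\Out(F_N)$.
\item[(2)] $|\Phi^{-1}|\le K_N|\Phi|^{3N-1}$ for all $\Phi\in\Aut(F_N)$.
\end{enumerate}
\end{thm}

For the lower bound, let $N\ge4$, $p\ge1$ and $q\ge0$ be integers. On the basis $x_0,\dots,x_{N-1}$ we define $\phi_{(N,p,q)}$ by
\begin{equation}
\label{equation_phi}
x_0\mapsto x_0^{-q}x_1x_0^{q},\qquad x_i\mapsto x_{i+1}\ \ (1\le i\le N-2),\qquad x_{N-1}\mapsto x_2^3(x_2x_3)^px_0 .
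\end{equation}
Two polynomials govern this family:
$$f_{(N,p)}(t)=t^N-pt^3-(p+3)t^2-1,\qquad B_{(N,p,q)}(t)=(t-2)f_{(N,p)}(t)-2q.$$
For $q\ge1$, the polynomial $B_{(N,p,q)}$ has exactly one real root $r_{(N,p,q)}$ greater than $2$ (Lemma~\ref{lem_root}).

\begin{thm}
\label{thm_family}
Every $\phi=\phi_{(N,p,q)}$ is fully irreducible. If $p\ge256$ and $q\ge1$, then
$$\lambda(\phi)\le r_{(N,p,q)}\qquad\text{and}\qquad\lambda(\phi^{-1})\ge pq.$$
\end{thm}

By Theorem~\ref{thm_UpperBound}, the entropy of $\phi^{-1}$ is at most three times the normalized entropy of $\phi$. The same family shows that this order is attained even when the normalized entropy is bounded.

\begin{thm}
\label{thm_small}
Let $\phi_N=\phi_{(N,1,0)}$. Then $\lambda(\phi_N)^N\to6$ as $N\to\infty$, while $\lambda(\phi_N^{-1})>3/2$ for every $N\ge4$.
\end{thm}

The shift form of our examples and their description by fibered classes follow an idea of Kin and Takasawa \cite{KT}. Over a compact subset of an open fibered face, the normalized entropy is bounded. To produce a different behavior, they let fibered classes of the magic manifold run to the boundary of the face. They adjusted the topology of the fiber by Dehn filling along boundary slopes, and read off the dilatations from a family of polynomials.

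Free-by-cyclic groups have a theory of fibered cones as well, see \cite{AHR,DKL2}. Here the monodromy and its inverse define two different entropy functions, and they need not degenerate in the same way at the boundary. This was the source of the examples in \cite{DKL1}. For fixed $p$ and $q$, we can also obtain all the $\phi_{(N,p,q)}$ from a single group $G_{(p,q)}$ with a $\mathbb Z^2$ subgroup, which serves as a cusp. We take fibered classes $\xi_N$ converging projectively to a class which is not fibered, and fill the cusp along the boundary slope of $\xi_N$. The effect of the exponents $p$ and $q$ on the monodromy is then spread over about $N$ iterates. For the inverse, both exponents act at every iterate.

The upper bound requires a different tool. The length of a word is the degree of its trace function on the $\SL_2(\mathbb C)$-character variety, which has dimension $3N-3$. This relation between length and degree appears in the work of Hadari \cite{Hadari} and Manon \cite{Manon}. We combine it with a count of algebraic relations in the manner of Perron, as in one of the proofs of Gabber's bound for the degree of the inverse of a polynomial automorphism (see \cite{BCW,Ploski}).

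The results can also be stated in Culler--Vogtmann's Outer space. Let $d$ be its asymmetric Lipschitz metric, see \cite{FM}. The {\it $\epsilon$-thick part} consists of the marked graphs of volume $1$ with no essential loop shorter than $\epsilon$.

\begin{cor}
\label{cor_outer}
Given $N\ge3$ and $\epsilon>0$, there is a constant $K$ such that
$$d(Y,X)\le(3N-4)\,d(X,Y)+K$$
for all $X,Y$ in the $\epsilon$-thick part. For $\epsilon\le 1/N$, the coefficient $3N-4$ cannot be replaced by a number smaller than $2N-2$.
\end{cor}

Theorem~\ref{thm_main} determines the order of growth of $C_N$, but not its exact value.

\begin{ques}[cf.\ Remark~\ref{rem_heuristic}]
\label{ques_exact}
Is $C_N=2N-2$ for every $N\ge3$?
\end{ques}

\section{Roots of polynomials}
\label{section_roots}

We begin with the facts about $f_{(N,p)}$ and $B_{(N,p,q)}$ that are needed later. In this section $N\ge4$ and $p\ge1$.

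\begin{lem}
\label{lem_root}
\begin{enumerate}
\item[(1)] For $q\ge1$, the polynomial $B_{(N,p,q)}$ has a unique real root $r_{(N,p,q)}>2$.
\item[(2)] If $n\ge2$, $p=n^{N-3}$ and $q=n^{N+1}$, then $r_{(N,p,q)}\le3n$.
\item[(3)] The polynomial $f_{(N,1)}$ has a unique positive root $r_N$, and $r_N^N\to6$ as $N\to\infty$. It also has a root of modulus less than $2/3$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $t>2$, the equation $B_{(N,p,q)}(t)=0$ is equivalent to
\begin{equation}
\label{equation_root}
1=pt^{3-N}+(p+3)t^{2-N}+t^{-N}+\frac{2q\,t^{-N}}{t-2}.
\end{equation}
The right hand side decreases strictly from $\infty$ to $0$ on $(2,\infty)$.

(2) At $t=3n$, the four terms on the right of (\ref{equation_root}) are at most $1/3$, $2/9$, $1/81$ and $1/81$. Their sum is less than $1$.

(3) The function $t^{3-N}+4t^{2-N}+t^{-N}$ decreases strictly from $\infty$ to $0$ on $(0,\infty)$. It equals $6$ at $t=1$, and tends to $0$ as $N\to\infty$ at each fixed $t>1$. Hence $r_N$ is unique, $r_N>1$ and $r_N\to1$. It follows that $r_N^N=r_N^3+4r_N^2+1\to6$. On the circle $|t|=2/3$ we have
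$$|t^N-t^3-1|\le\tfrac{121}{81}<\tfrac{144}{81}=|4t^2|,$$
so $f_{(N,1)}$ has two roots inside this circle by Rouch\'e's theorem.
\end{proof}

\begin{lem}
\label{lem_irreducible}
Let $A$ be an integer matrix of determinant $\pm1$ with no eigenvalue on the unit circle. Suppose that its eigenvalues in the open unit disk, counted with multiplicity, are either
\begin{enumerate}
\item[(a)] a single number, or
\item[(b)] two non-real numbers $\alpha,\overline\alpha$.
\end{enumerate}
Then the characteristic polynomial of $A$ is irreducible over $\mathbb Q$.
\end{lem}

\begin{proof}
A nonconstant monic factor over $\mathbb Q$ has integer coefficients and constant term $\pm1$. It has no root on the unit circle, so it has a root in the open disk. In both cases it then has all the roots in the open disk. Hence there is only one irreducible factor.
\end{proof}

\begin{lem}
\label{lem_powers}
Let $A$ be an integer matrix with characteristic polynomial $f=f_{(N,p)}$. For every $k\ge1$, the characteristic polynomial of $A^k$ is irreducible over $\mathbb Q$.
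\end{lem}

\begin{proof}
On the unit circle, $|t^N-pt^3-1|\le p+2<|(p+3)t^2|$. So $f$ has no root on the circle and exactly two roots inside it. For $-1\le t\le1$ we have
$$f(t)=(t^N-1)-t^2(pt+p+3)<0.$$
Thus the two roots are non-real numbers $\alpha,\overline\alpha$, and $f$ is irreducible by Lemma~\ref{lem_irreducible}. By the same lemma, it is enough to prove that $\alpha^k$ is not real.

Suppose that $\alpha^k=\overline\alpha^{\,k}$. An element of the Galois group of $f$ which fixes $\alpha$ sends $\overline\alpha$ to a root $\beta\ne\alpha$ with $\beta^k=\alpha^k$. Then $|\beta|<1$, so $\beta=\overline\alpha$. Therefore $\overline\alpha\in\mathbb Q(\alpha)$, and $\zeta=\overline\alpha/\alpha\neq1$ is a root of unity in $\mathbb Q(\alpha)$. This field has a real embedding, because $f(1)<0$ and so $f$ has a real root. Hence $\zeta=-1$ and $f(-\alpha)=0$. By irreducibility $f(-t)=\pm f(t)$. This is impossible, since $f$ has nonzero terms of degrees $0$ and $3$.
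\end{proof}

\section{Word length and trace functions}
\label{section_length}

\subsection{Estimates for stretch factors}
\label{subsection_estimates}

The following facts are immediate from the definition of $\lambda(\phi)$.
\begin{itemize}
\item $\lambda(\phi)$ is at least the spectral radius of the action of $\phi$ on $H_1(F_N;\mathbb Z)$.
\item $\lambda(\phi)\ge\limsup_k\|\phi^k(w)\|^{1/k}$ for every $w\in F_N$.
\item If $\phi$ is represented by an $r$-Lipschitz self-map of a finite metric graph which fixes a vertex, then $\lambda(\phi)\le r$.
\end{itemize}
We also use the criterion of Gersten and Stallings \cite{GS}. If every positive power of $\phi$ has an irreducible characteristic polynomial on $H_1(F_N;\mathbb Z)$, then $\phi$ is fully irreducible. Indeed, an invariant conjugacy class of proper free factors gives a proper invariant subspace of $H_1(F_N;\mathbb Q)$.

For $\Psi\in\Aut(F_N)$, put $b(\Psi)=\sum_x(|\Psi(x)|-1)$, where $x$ runs over the basis. We need Cooper's bounded cancellation lemma \cite{Cooper} in the following form: if the product $uv$ is reduced, then
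$$|\Psi(uv)|\ge|\Psi(u)|+|\Psi(v)|-2b(\Psi).$$
To see the constant, subdivide the rose so that the map representing $\Psi$ sends edges to edges. This map is a composition of $b(\Psi)$ Stallings folds \cite{Stallings}. In the universal cover, a fold sends a geodesic into the $1$-neighborhood of the geodesic joining the images of its endpoints. These errors add up under composition, since folds are $1$-Lipschitz.

Suppose that a cyclically reduced word $w$ is cut into $k$ subwords $w_1,\dots,w_k$. Applying the inequality repeatedly to high powers of $w$ gives
\begin{equation}
\label{equation_cancel}
\|\Psi(w)\|\ge\sum_{i=1}^k|\Psi(w_i)|-2k\,b(\Psi).
\end{equation}

\begin{lem}
\label{lem_growth}
Let $\Psi\in\Aut(F_N)$, let $y$ be a basis element, and put $m=\|\Psi(y)\|$. Suppose that $b(\Psi)\le3m$, and that the image of each basis element contains at most $m/52$ letters other than $y^{\pm1}$. Then $\lambda(\Psi)\ge m/2$.
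\end{lem}

\begin{proof}
Call a cyclically reduced word {\it good} if the proportion of its letters other than $y^{\pm1}$ is at most $1/26$. Let $w$ be a good word of length $l$ with $e$ such letters. If $e=0$, then $\|\Psi(w)\|=ml$. Otherwise cut $w$, cyclically, into these $e$ letters and at most $e$ powers of $y$. Since $|\Psi(y^j)|\ge|j|m$, the inequality (\ref{equation_cancel}) gives
$$\|\Psi(w)\|\ge m(l-e)-12me\ge ml/2.$$
In either case, the cyclic reduction of $\Psi(w)$ has at most $ml/52\le\|\Psi(w)\|/26$ letters other than $y^{\pm1}$. So it is good. Starting from $w=y$, we obtain $\|\Psi^k(y)\|\ge(m/2)^k$ for all $k$.
\end{proof}

The next lemma is a standard consequence of Helly's theorem for trees.

\begin{lem}
\label{lem_Helly}
Let $\phi\in\Out(F_N)$, and let $D$ be the maximum of $\|\phi(w)\|$ over the words $w$ of length at most $2$. Then $\|\phi\|\le D+1$.
\end{lem}

\begin{proof}
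Let $g_1,\dots,g_N$ be the images of the basis under a representative of $\phi$. In the Cayley tree, the points moved at most $D$ by $g_i$ form the closed $(D-\|g_i\|)/2$-neighborhood of the axis of $g_i$. If the axes of $g_i$ and $g_j$ are at distance $\delta>0$, then
$$\|g_i\|+\|g_j\|+2\delta=\|g_ig_j\|\le D.$$
So these neighborhoods intersect pairwise, and hence they have a common point. A nearest vertex is moved at most $D+1$ by every $g_i$. Conjugating by this vertex gives the required representative.
\end{proof}

\subsection{The ring of trace functions}
\label{subsection_trace}

Let $V=\mathrm{Hom}(F_N,\SL_2(\mathbb C))=\SL_2(\mathbb C)^N$. Consider the polynomials in the entries of $N$ matrices of size $2$ which are invariant under simultaneous conjugation. Let $R$ be the ring of their restrictions to $V$, and let $R_m\subset R$ consist of the restrictions of those of degree at most $m$. The ring $R$ is the coordinate ring of the character variety. It is an integral domain of dimension
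$$\nu=3N-3.$$
By Hilbert's theorem, the invariant polynomials are generated by finitely many homogeneous ones. Every element of $R_m$ is a polynomial of degree at most $m$ in these generators. Hence there is a constant $K$ with
\begin{equation}
\label{equation_Hilbert}
\dim_{\mathbb C}R_m\le Km^{\nu}\qquad(m\ge1).
\end{equation}
By Noether normalization, there are algebraically independent elements $g_1,\dots,g_\nu\in R$ such that $R$ is integral over $\mathbb C[g]=\mathbb C[g_1,\dots,g_\nu]$. Fix an integer $c\ge1$ with $g_i\in R_c$ for all $i$. These choices depend only on $N$.

On $\SL_2(\mathbb C)$, the inverse of a matrix is its adjugate. The adjugate is linear in the entries and commutes with conjugation. This has two consequences. First, the function $\tau_w(\rho)=\tr\,\rho(w)$ lies in $R_{\|w\|}$. Second, each $\phi\in\Out(F_N)$ acts on $R$ by a ring automorphism $\phi^*$, given by $(\phi^*h)(\rho)=h(\rho\circ\Phi)$ for any representative $\Phi$, and
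\begin{equation}
\label{equation_pullback}
\phi^*\tau_w=\tau_{\phi(w)},\qquad\phi^*R_m\subset R_{m\|\phi\|}.
\end{equation}

\begin{lem}
\label{lem_curve}
There is a family $\rho_t\in V$, $t\ge1$, whose matrices have entries of size $O(t)$, such that for each $w\ne1$ the function $t^{-\|w\|}\tau_w(\rho_t)$ has a nonzero limit as $t\to\infty$.
\end{lem}

\begin{proof}
Choose $2N$ distinct lines $L_s\subset\mathbb C^2$, one for each basis element or inverse $s$. Let $P_s$ be the projection onto $L_s$ along $L_{s^{-1}}$. The formula
$$\rho_t(s)=tP_s+t^{-1}P_{s^{-1}}$$
defines an element of $V$. If $w=s_1\cdots s_l$ is cyclically reduced, then $t^{-l}\tau_w(\rho_t)$ tends to $\tr(P_{s_1}\cdots P_{s_l})$. The matrices $P_s$ have rank one. So this trace vanishes only if the image of some $P_{s_{j+1}}$ equals the kernel of $P_{s_j}$, with indices modulo $l$. That would mean $s_{j+1}=s_j^{-1}$.
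\end{proof}

\begin{prop}
\label{prop_length}
There is a constant $K'$, depending only on $N$, such that
$$\|w\|\le K'\,\|\phi\|^{3N-4}\,\|\phi(w)\|$$
for all $\phi\in\Out(F_N)$ and $w\in F_N$.
\end{prop}

\begin{proof}
We may assume $w\ne1$. Put $n=c\|\phi\|$ and $e=\|\phi(w)\|$. Let $M$ be the least integer with
$$M>2^{\nu}\,\nu!\,K\,n^{\nu-1}e.$$
Consider the products
$$g_1^{a_1}\cdots g_\nu^{a_\nu}\,\tau_w^{\,j},\qquad a_1+\cdots+a_\nu\le M,\quad 0\le j\le nM/e,$$
with nonnegative integer exponents. The number of choices of exponents is at least
$$\frac{M^\nu}{\nu!}\cdot\frac{nM}{e}>K(2nM)^\nu.$$
By (\ref{equation_pullback}), the map $\phi^*$ sends all these products into $R_{2nM}$. Since $\phi^*$ is injective, (\ref{equation_Hilbert}) shows that the products are linearly dependent. In other words, there is a nonzero polynomial $P\in\mathbb C[g][T]$ with $P(\tau_w)=0$, whose total degree in $g_1,\dots,g_\nu$ is at most $M$.

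Let $Q$ be the minimal polynomial of $\tau_w$ over $\mathbb C(g)$. The element $\tau_w$ is integral over $\mathbb C[g]$, and $\mathbb C[g]$ is integrally closed. So $Q$ is a monic polynomial in $\mathbb C[g][T]$, and it divides $P$ in this ring. Total degree in $g_1,\dots,g_\nu$ is additive under products. Hence every coefficient of $Q$ has degree at most $M$.

Now evaluate at the representations $\rho_t$ of Lemma~\ref{lem_curve}. We have $g_i(\rho_t)=O(t^c)$, so the coefficients of $Q$ are $O(t^{cM})$. The modulus of a root of a monic polynomial is at most $1$ plus the largest modulus of a coefficient. Thus $\tau_w(\rho_t)=O(t^{cM})$, and Lemma~\ref{lem_curve} gives $\|w\|\le cM$. Since $\nu-1=3N-4$, this is the desired inequality.
\end{proof}

\section{The groups $G_{(p,q)}$}
\label{section_group}

In Section~\ref{subsection_classes} we describe the fibered classes which give the automorphisms (\ref{equation_phi}). Their stretch factors are estimated in Section~\ref{subsection_stretch}. Rank $3$ needs a separate example, given in Section~\ref{subsection_three}. The theorems are proved in Section~\ref{subsection_proofs}.

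\subsection{Fibered classes and Dehn filling}
\label{subsection_classes}

For $p\ge1$ and $q\ge0$, let
$$G_{(p,q)}=\langle a,z,s,t\mid st=ts,\ \ tzt^{-1}=z^{-q}az^q,\ \ sas^{-1}=Wz\rangle,$$
where $W=(tat^{-1})^3(tat^{-1}\cdot t^2at^{-2})^p$. We call a surjective homomorphism to $\mathbb Z$ {\it fibered} if its kernel is free of finite rank. Define $\xi_N$ and $\xi_\infty$ by letting them vanish on $a$ and $z$, and setting
$$\xi_N(t)=1,\quad\xi_N(s)=N-1,\qquad\xi_\infty(t)=0,\quad\xi_\infty(s)=1.$$
Then $\xi_N/(N-1)\to\xi_\infty$. The kernel of $\xi_N$ on the cusp subgroup $\langle s,t\rangle$ is generated by $\gamma_N=st^{1-N}$, the {\it boundary slope} of $\xi_N$.

\begin{lem}
\label{lem_classes}
\begin{enumerate}
\item[(1)] For $N\ge4$, the class $\xi_N$ is fibered. The formulas {\rm(\ref{equation_phi})} define an automorphism of $F_N$, whose mapping torus is the quotient of $G_{(p,q)}$ by the normal closure of $\gamma_N$.
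\item[(2)] The class $\xi_\infty$ is not fibered.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $\gamma=\gamma_N$, $x_0=z$ and $x_i=t^{i-1}at^{1-i}$ for $1\le i\le N-1$. In the generators $t,\gamma,x_0,\dots,x_{N-1}$, the relations say that conjugation by $t$ acts by
$$\gamma\mapsto\gamma,\quad x_0\mapsto x_0^{-q}x_1x_0^q,\quad x_i\mapsto x_{i+1}\ (1\le i\le N-2),\quad x_{N-1}\mapsto\gamma^{-1}x_2^3(x_2x_3)^px_0\gamma.$$
The subgroup generated by the images contains $\gamma$ and $x_2,\dots,x_{N-1}$. Hence it contains $x_0$, and then $x_1$. So this is an automorphism of the free group of rank $N+1$, and $G_{(p,q)}$ is its mapping torus. Setting $\gamma=1$ gives (\ref{equation_phi}).

(2) Eliminate $a$ by the second relation. Then $G_{(p,q)}$ is an HNN extension of the free group on $t,z$, with stable letter $s$ and associated subgroups $\langle t,a\rangle$ and $\langle t,Wz\rangle$. The exponent sums of $z$ in $a$ and in $Wz$ are $1$ and $2p+4$. So both subgroups have rank two, and the second is proper. It follows that the kernel of $\xi_\infty$ is not finitely generated.
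\end{proof}

\subsection{Stretch factors of $\phi_{(N,p,q)}$ and its inverse}
\label{subsection_stretch}

Write $\phi=\phi_{(N,p,q)}$.

\begin{lem}
\label{lem_forward}
If $q\ge1$, then $\lambda(\phi)\le r_{(N,p,q)}$.
\end{lem}

\begin{proof}
Consider the graph with two vertices $v,v'$, loops $x_1,\dots,x_{N-1}$ at $v$, a loop $y$ at $v'$, and an edge $e$ from $v$ to $v'$. Identify its fundamental group at $v$ with $F_N$ by $x_0=eye^{-1}$. Then $\phi$ is represented by the map which sends both vertices to $v$ and is given on edges by
$$e\mapsto ey^{-q}e^{-1},\quad y\mapsto x_1,\quad x_i\mapsto x_{i+1}\ (1\le i\le N-2),\quad x_{N-1}\mapsto x_2^3(x_2x_3)^peye^{-1}.$$
Let $r=r_{(N,p,q)}$. Give the edges $y$, $x_i$ and $e$ the lengths $1$, $r^i$ and $q/(r-2)$. The image of $e$ has length $2q/(r-2)+q=rq/(r-2)$. The image of $x_{N-1}$ has length
$$(p+3)r^2+pr^3+1+\frac{2q}{r-2}=r^N,$$
by (\ref{equation_root}). Thus every edge is stretched by the factor $r$, and the map can be taken to be $r$-Lipschitz.
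\end{proof}

\begin{lem}
\label{lem_backward}
If $p\ge256$ and $q\ge1$, then $\lambda(\phi^{-1})\ge pq$.
\end{lem}

\begin{proof}
Put $y=x_1x_2$, and use the basis $x_0,x_1,y,x_3,\dots,x_{N-1}$. Let
$$u=y^{-p}x_1^{-3}x_{N-1}.$$
Solving (\ref{equation_phi}), we find that the inverse $\Psi$ is given by
$$\Psi(x_0)=u,\qquad\Psi(x_1)=u^qx_0u^{-q},\qquad\Psi(y)=u^qx_0u^{-q}x_1,\qquad\Psi(x_3)=x_1^{-1}y,$$
and $\Psi(x_i)=x_{i-1}$ for $4\le i\le N-1$. Since $N-1\ge3$, these words are reduced as written, and $\Psi(y)$ is cyclically reduced. Its length is
$$m=2q(p+4)+2.$$
We have $b(\Psi)=(p+3)+(m-2)+(m-1)+1\le3m$. Each image contains at most
$$8q+2\le\frac{5m}{p+4}\le\frac{m}{52}$$
letters other than $y^{\pm1}$. Lemma~\ref{lem_growth} gives $\lambda(\Psi)\ge m/2\ge pq$.
\end{proof}

\subsection{Rank three}
\label{subsection_three}

\begin{lem}
\label{lem_three}
For each $n\ge156$, there is a fully irreducible $\phi\in\Out(F_3)$ with $\lambda(\phi)\le32n$ and $\lambda(\phi^{-1})\ge n^4$.
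\end{lem}

\begin{proof}
Let $x,y,z$ be a basis, and put
$$u=x^{-n}y,\qquad v=u^{-n}z,\qquad g=v^{-n}uv^n,\qquad h=(xg)^{-n}v(xg)^n.$$
The triples $(x,u,z)$, $(x,u,v)$, $(x,g,v)$ and $(x,g,h)$ are bases in turn. So
$$\Psi(x)=xh,\qquad\Psi(y)=g,\qquad\Psi(z)=x$$
defines an automorphism. Let $\phi$ be the class of $\Psi^{-1}$.

In the basis $x,g,h$ we have
$$v^k=(xg)^nh^k(xg)^{-n},\qquad u^k=v^ng^kv^{-n},\qquad y=x^nu,\qquad z=u^nv.$$
Thus $x,y,z$ have length at most $16n$ in this basis, and at most $32n$ in the basis $xh,g,x$. Hence $\lambda(\phi)\le32n$.

In the basis $x,y,z$, the following words are reduced:
$$v=(y^{-1}x^n)^nz,\qquad g=v^{1-n}\,z^{-1}x^{-n}yz\,v^{n-1},\qquad xh=x(xg)^{-n}v(xg)^n.$$
Here $g$ begins with $z^{-1}$ and ends with $z$, and so $xh$ is cyclically reduced. We have $|v|\ge n^2$, $|g|\ge n^3$ and $m=\|xh\|\ge2n^4$. The numbers of letters other than $x^{\pm1}$ in $v$, $g$ and $xh$ are $n+1$, $2n^2+1$ and $4n^3+3n+1$. These are all at most $6n^3\le m/52$. Moreover $b(\Psi)\le3m$, since $xh$ is the longest of the three images. By Lemma~\ref{lem_growth}, $\lambda(\Psi)\ge n^4$.

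The action of $\Psi$ on homology has the matrix
$$\begin{pmatrix}n^2+1&-n&1\\-n&1&0\\1&0&0\end{pmatrix},$$
with characteristic polynomial $t^3-(n^2+2)t^2+1$. By Rouch\'e's theorem, two of its roots are inside the unit circle and one is outside. So Lemma~\ref{lem_irreducible}(a) applies to every positive power of the inverse matrix, and $\phi$ is fully irreducible.
\end{proof}

\subsection{Proofs of theorems}
\label{subsection_proofs}

\begin{proof}[Proof of Theorem~\ref{thm_UpperBound}]
(1) Apply Proposition~\ref{prop_length} to the elements $\phi^{-1}(w)$ with $|w|\le2$. Then Lemma~\ref{lem_Helly} gives
$$\|\phi^{-1}\|\le2K'\|\phi\|^{3N-4}+1\le(2K'+1)\|\phi\|^{3N-4}.$$
Apply this to $\phi^k$, take $k$-th roots, and let $k\to\infty$. We obtain $\lambda(\phi^{-1})\le\lambda(\phi)^{3N-4}$.

(2) Extend $\Phi$ to $F_{N+1}=F_N*\langle z\rangle$ by $z\mapsto z$. For a basis element $x$ of $F_N$, the word $w=\Phi^{-1}(x)z$ satisfies $\|w\|=|\Phi^{-1}(x)|+1$ and $\|\Phi(w)\|=2$. Now use Proposition~\ref{prop_length} in rank $N+1$.
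\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_family}]
On homology, $\phi_{(N,p,q)}$ acts by
$$x_0\mapsto x_1\mapsto\cdots\mapsto x_{N-1}\mapsto x_0+(p+3)x_2+px_3.$$
This is the companion matrix of $f_{(N,p)}$. By Lemma~\ref{lem_powers} and the criterion in Section~\ref{subsection_estimates}, $\phi_{(N,p,q)}$ is fully irreducible. The two inequalities are Lemmas~\ref{lem_forward} and \ref{lem_backward}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The upper bound is contained in Theorem~\ref{thm_UpperBound}(1). For $N\ge4$ and $n\ge256$, take $\phi=\phi_{(N,p,q)}$ with $p=n^{N-3}$ and $q=n^{N+1}$. Theorem~\ref{thm_family} and Lemma~\ref{lem_root}(2) give
$$C_N\ge\frac{\log pq}{\log r_{(N,p,q)}}\ge\frac{(2N-2)\log n}{\log3n}.$$
The right hand side tends to $2N-2$ as $n\to\infty$. For $N=3$, Lemma~\ref{lem_three} gives $C_3\ge4\log n/\log32n$, which tends to $4$.
\end{proof}

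\begin{proof}[Proof of Theorem~\ref{thm_small}]
Let $r_N$ be as in Lemma~\ref{lem_root}(3). On the rose in which $x_i$ has length $r_N^i$, the automorphism $\phi_N$ is represented by an $r_N$-Lipschitz map. Since $r_N$ is also an eigenvalue on homology, $\lambda(\phi_N)=r_N$. Hence $\lambda(\phi_N)^N\to6$. By the same lemma, $\phi_N^{-1}$ has an eigenvalue on homology of modulus greater than $3/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_outer}]
Let $X_0$ be the standard rose with petals of length $1/N$. Then
$$d(X_0,X_0\phi)=\log\sup_{w\ne1}\frac{\|\phi(w)\|}{\|w\|}.$$
By Lemma~\ref{lem_Helly}, this lies between $\log\|\phi\|-\log3$ and $\log\|\phi\|$. Since $d(X_0\phi,X_0)=d(X_0,X_0\phi^{-1})$, Theorem~\ref{thm_UpperBound}(1) proves the inequality for points in the orbit of $X_0$. The group $\Out(F_N)$ acts cocompactly on the $\epsilon$-thick part. So every thick point is within a bounded distance of this orbit in both directions, and the inequality follows.

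If $\epsilon\le1/N$, the orbit of $X_0$ lies in the $\epsilon$-thick part. Applying an inequality of this form to $X_0$ and $X_0\phi^k$, with $k\to\infty$, shows that its coefficient is at least $C_N\ge2N-2$.
\end{proof}

\begin{rem}
\label{rem_heuristic}
{\rm
The following heuristic led to the family (\ref{equation_phi}) and to Question~\ref{ques_exact}. Fold a rose with long petals onto a rose with short ones. As the graph shrinks past a given scale, short loops can be created $N$ times, and separate short subgraphs can be joined $N-1$ times. Each of these $2N-1$ events can multiply the length of a preimage by the factor through which the graph shrinks. One such factor is lost when the graph is rescaled, which leaves the exponent $2N-2$. In (\ref{equation_phi}), the exponent $p$ creates a short loop, and the exponent $q$ joins a short loop to the rest. Only the first kind of event is visible in homology. We have not turned this picture into an upper bound, because it does not account for folds between edges of comparable length.
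}
\end{rem}

\end{document}
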